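\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cOE}{\mathcal{O}_{\mathcal{E}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\tA}{\widetilde{\mathbb{A}}}
\newcommand{\tM}{\widetilde{M}}
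\newcommand{\crys}{\mathrm{crys}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\title[Wach modules over ramified $p$-adic fields]{On a noetherian theory of Wach modules over ramified $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field with perfect residue field $k$ and arbitrary ramification. From an explicit formal group law we construct an operator $\Theta$ on $W(k)[[u]]$. We show that lattices in semi-stable representations of $G_K$ are equivalent to finite free $W(k)[[u]]$-modules with a Frobenius map and an action of $\Theta$, and that the crystalline ones are those on which $\Theta$ vanishes modulo $u$. Consequently, a Breuil--Kisin module comes from a crystalline lattice if and only if one explicit matrix of power series is integral. The same operator describes all $\Zp$-representations of $G_K$ and their Galois cohomology.

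\vspace{2ex}
Soit $K$ un corps $p$-adique de corps r\'esiduel parfait $k$ et de ramification arbitraire. \`A partir d'une loi de groupe formel explicite, nous construisons un op\'erateur $\Theta$ sur $W(k)[[u]]$. Nous montrons que les r\'eseaux des repr\'esentations semi-stables de $G_K$ \'equivalent aux $W(k)[[u]]$-modules libres de rang fini munis d'un Frobenius et d'une action de $\Theta$, les r\'eseaux cristallins \'etant ceux o\`u $\Theta$ s'annule modulo $u$. Ainsi, un module de Breuil--Kisin provient d'un r\'eseau cristallin si et seulement si une matrice explicite de s\'eries formelles est enti\`ere. Le m\^eme op\'erateur d\'ecrit toutes les $\Zp$-repr\'esentations de $G_K$ et leur cohomologie galoisienne.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$, and let $G_K$ be its absolute Galois group. J.-M. Fontaine's $(\varphi,\Gamma)$-modules (\cite{Fon90}) encode a $\Zp$-representation of $G_K$ by finitely many matrices of Laurent series in one variable. For absolutely unramified $K$, crystalline representations can be encoded by power series. Put $\mu:=[\epsilon]-1$ as usual. A \emph{Wach module} is a finite free $W(k)[[\mu]]$-module with a Frobenius structure, which is an isomorphism after inverting $\varphi(\mu)/\mu$, and a commuting action of the cyclotomic Galois group $\Gamma_K$, which is trivial modulo $\mu$.

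\begin{theorem}[L. Berger, {\cite[Proposition III.4.2]{Ber04}}]
If $K$ is absolutely unramified, lattices in crystalline representations of $G_K$ are equivalent to Wach modules.
\end{theorem}

The strength of this theorem is that the coefficient ring is a ring of power series and the operators are explicit. This leads to the following question.

\begin{question}
For ramified $K$, can crystalline lattices be described by explicit operators on finite free modules over a noetherian ring?
\end{question}

T. Watanabe \cite{Wat24} extended Berger's theorem to all $K$ by passing to the perfect ring $\widetilde{\mathbb A}_K^+$, which is not noetherian. Results of Watanabe and D. Pentland (\cite{Wat26}) show that the natural candidates for a coefficient ring inside Fontaine's ring $\mathbb A_K$ fail. The other classifications valid for all $K$ and all Hodge--Tate weights (\cite{Liu10,Gao23,BS23,DL}) also involve a Galois action or a descent datum over a non-noetherian ring.

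We answer the question affirmatively. To do so, we leave the cyclotomic tower and replace $\gamma-1$, for $\gamma\in\Gamma_K$, by an operator which does not come from an automorphism. Fix a uniformizer $\pi$ of $K$. Let $E\in W(k)[u]$ be its minimal polynomial, multiplied by a unit so that $E(0)=p$. Let $\fS:=W(k)[[u]]$, with the Frobenius map $\varphi(u)=u^p$. We put
\[
\lambda_n:=\prod_{i=0}^{n-1}\varphi^i(E/p),\qquad \lambda:=\lim_n\lambda_n,\qquad \ell(X):=\sum_{n\ge0}\lambda_nX^{p^n}.
\]
The series
\[
F(X,Y)=\sum F_{ij}X^iY^j:=\ell^{-1}(\ell(X)+\ell(Y)),\qquad v(X)=\sum v_nX^n:=\ell^{-1}(E\,\ell^\varphi(X))
\]
have coefficients in $\fS$, and there is a unique $s\in(p,u)\fS$ with $\ell(s)=p\lambda$. Let $[m]$ denote multiplication by $m$ in the formal group law $F$. We define continuous $W(k)$-linear operators on $\fS$ by
\[
\Theta(u^m):=[m](s)\,u^m,\qquad \Theta^{[n]}(u^m):=\bigl([m](s)\bigr)^nu^m.
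\]
Each $\Theta^{[n]}$ is uniquely a series $\sum_ja_{nj}\Theta^j$ with $a_{nj}\in\fS$ (Proposition \ref{prop:D}). Hence it makes sense on any finite $\fS$-module with a topologically nilpotent operator $\Theta$.

\begin{definition}[Definition \ref{def:phiTheta}]
A \emph{$(\varphi,\Theta)$-module over $\fS$} is a finite free $\fS$-module $N$ with an isomorphism $(\varphi^*N)[1/E]\cong N[1/E]$ and a continuous $W(k)$-linear operator $\Theta$, whose powers tend to $0$ uniformly, such that
\[
\Theta(xm)=\sum_{i,j}F_{ij}\,\Theta^{[i]}(x)\,\Theta^{[j]}(m),\qquad
\Theta(\varphi(m))=\sum_nv_n\,\varphi(\Theta^{[n]}(m))
\]
for all $x\in\fS$ and $m\in N$. It is \emph{crystalline} if $\Theta(N)\subseteq uN$.
\end{definition}

\begin{remark}\leavevmode
\begin{itemize}
\item The operator $\gamma-1$ obeys the Leibniz rule of the multiplicative law $X+Y+XY$. The first formula is the Leibniz rule of $F$.
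\item In the second formula we use the canonical extension of $\Theta$ to $N[1/E]$.
\item The operator $\Theta$ is determined by its values on a basis. A $(\varphi,\Theta)$-module of rank $d$ is thus a pair of $d\times d$ matrices satisfying one equation (Remark \ref{rem:matrices}).
\end{itemize}
\end{remark}

Our main theorem holds for all $p$, all $K$ and all Hodge--Tate weights.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
The category of $(\varphi,\Theta)$-modules over $\fS$ is equivalent to the category of $G_K$-stable lattices in semi-stable representations via
\[
N\mapsto T(N):=\bigl(W(\mathbb C_p^\flat)\otimes_\fS N\bigr)^{\varphi=1}.
\]
The representation $T(N)[1/p]$ is crystalline if and only if $\Theta(N)\subseteq uN$.
\end{theorem}

In the crystalline case, $\Theta$ can be computed from $\varphi$. This determines the essential image of M. Kisin's functor (\cite{Kis06}) on crystalline lattices.

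\begin{theorem}[Theorem \ref{thm:criterion}]\label{intro:criterion}
Let $N$ be a Breuil--Kisin module with Frobenius matrix $P$. Let $Z$ be the unique matrix over $W(k)[1/p][[u]]$ with $Z(0)=1$ and $ZP=P(0)\varphi(Z)$. Then $N$ comes from a $G_K$-stable lattice in a crystalline representation if and only if $Z^{-1}\Theta(Z)$ has entries in $\fS$.
\end{theorem}

Kisin's monodromy condition, by contrast, depends only on $N[1/p]$, so it does not detect whether the lattice is stable under $G_K$. We also obtain analogs of the theorems of Fontaine and L. Herr (\cite{Her98}) over the imperfect ring $\cOE:=\fS[1/u]^\wedge_p$.

\begin{theorem}[Theorems \ref{thm:etale} and \ref{thm:Herr}]\label{intro:etale}
The category of $(\varphi,\Theta)$-modules $M$ over $\cOE$ is equivalent to the category of all finitely generated $\Zp$-representations of $G_K$. The Galois cohomology of $T(M)$ is computed by the complex
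\[
M\xrightarrow{(\varphi-1,\ \Theta)}M\oplus M\xrightarrow{(\Theta,\ 1-\varphi')}M,
\]
where $\varphi'$ is the universal operator such that $\Theta\circ\varphi=\varphi'\circ\Theta$.
\end{theorem}

The categories fit into the following diagram.
\[\begin{tikzcd}
\Mod^{\crys}_{\varphi,\Theta}(\fS)\arrow[r,hook]\arrow[d,"\cong"']&\Mod_{\varphi,\Theta}(\fS)\arrow[r,hook]\arrow[d,"\cong"']&\Mod_{\varphi,\Theta}(\cOE)\arrow[d,"\cong"']\\
\Rep^{\crys}_{\Zp}(G_K)\arrow[r,hook]&\Rep^{\st}_{\Zp}(G_K)\arrow[r,hook]&\Rep_{\Zp}(G_K)
\end{tikzcd}\]

We outline the proofs. The first step is that the operators $\sum a_n\Theta^{[n]}$ are closed under composition and that $\Theta$ alone generates them. Next, over $\Ainf$ the law $F$ becomes isomorphic to $X+Y+\ft XY$, where $\ft$ generates the ideal $\varphi^{-1}(\mu)\Ainf$. This gives a Taylor formula for the Galois action in terms of the $\Theta^{[n]}$. It also shows that a lattice is stable under $\Theta$ exactly when the $n$-th finite differences of its Galois orbits are divisible by $\ft^n$. Finally, this divisibility can be tested in $B_\dR^+$, where it turns out to express semi-stability. We use Kisin's results and the description of all Galois representations by Laurent $F$-crystals (\cite{Wu21,BS23}). We use none of the classifications of lattices mentioned above.

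Several ideas come from earlier work. V. Drinfeld \cite{Dri} attached a one-dimensional formal group to every prism. Our $F$ is modeled on it, and its Cartier dual plays the role of the ring $A^{(2)}_{\st}$ of H. Du and T. Liu \cite{DL}; we neither need nor prove these identifications. Analogs of the $q$-derivative attached to formal group laws were studied by S. Devalapurkar and M. Misterka \cite{DM}. Testing finite differences of the Galois action against Fontaine's ideals $I^{[n]}$ is a technique familiar from Liu's work (\cite{Liu08,Liu10}).

The closest earlier results are the following. Over cyclotomic rings, prismatic crystals were described by a single operator by M. Gros, B. Le Stum and A. Quir\'os \cite{GLQ} and by Z. Liu \cite{ZL}. For general $K$, B. Antieau, A. Krause and T. Nikolaus \cite{AKN} compute the prismatic cohomology of Breuil--Kisin twists by a two-term complex over $\fS$. X. Caruso's $(\varphi,\tau)$-modules (\cite{Car13}) describe all representations, and Herr complexes for them are studied in \cite{GZ,DZ}. However, $\tau$ acts only after a scalar extension to a much larger ring, whereas $\Theta$ acts on the module itself. Like all theories based on the Kummer tower, ours depends on $\pi$, and it does not have the compatibility with ramified extensions of $K$ proved in \cite{Wat24}.

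\subsection*{Notation}
We put $W:=W(k)$, $K_0:=W[1/p]$, $\fm:=(p,u)\fS$, $\Ainf:=W(\cO_{\mathbb C_p}^\flat)$ and $\tA:=W(\mathbb C_p^\flat)$. We fix a compatible system $\pi^\flat$ of $p$-power roots of $\pi$, with stabilizer $G_\pi\subseteq G_K$. We embed $\fS\subseteq\Ainf$ and $\cOE\subseteq\tA$ by $u\mapsto[\pi^\flat]$. Then $E$ generates the kernel of $\theta\colon\Ainf\to\cO_{\mathbb C_p}$. We fix $\ft\in\Ainf\setminus p\Ainf$ with $\varphi(\ft)=E\ft$; it exists by successive approximation modulo powers of $p$. It is a unit in $\tA$, and $\ft^{p-1}\equiv E\bmod p$. If $f$ is a power series and $\psi$ is a ring homomorphism, $f^\psi$ is obtained by applying $\psi$ to the coefficients of $f$.

The rings $\fS$ and $\Ainf$ carry the $(p,u)$-adic topology, $\cOE$ and $\tA$ carry the weak topology, and finitely generated modules carry the canonical topology (\cite[\S1.1]{Wat24}). A \emph{lattice} in a finitely generated $\cOE$-module $M$ is a finitely generated $\fS$-submodule $L$ which generates $M$. The submodules $p^rM+u^jL$ form a basis of neighborhoods of $0$. We write $\tM:=\tA\otimes_{\cOE}M\supseteq M$. A \emph{null sequence} is a sequence tending to $0$.

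\section{Preliminaries}
In this section we construct $\Theta$ and study the modules on which it acts.

\subsection{A formal group law over $\fS$}
Let $A$ be a $p$-torsion free $\mathbb Z_{(p)}$-algebra with a Frobenius lift $\varphi$, and let $a\in A$. We say that $f\in XA[1/p][[X]]$ is \emph{of type $a$} if $f(X)-\frac apf^\varphi(X^p)\in A[[X]]$.

\begin{lemma}[Functional equation lemma, {\cite[\S2.2]{Haz78}}]\label{lem:Haz}
Let $f\equiv X\bmod X^2$ be of type $a$.
\begin{enumerate}
\item $f^{-1}(f(X)+f(Y))\in A[[X,Y]]$.
\item If $g$ is of type $a$, then $f^{-1}(g(X))\in A[[X]]$.
\item If $g,h\in XA[[X]]$ and $f(g)-f(h)\in pA[[X]]$, then $g\equiv h\bmod p$.
\end{enumerate}
\end{lemma}

We have $\ell(X)=X+\frac Ep\ell^\varphi(X^p)$. Hence $\ell$ and $E\ell^\varphi$ are of type $E$ over $\fS$. So $F$ is a formal group law over $\fS$, and $v=EX+\cdots$ is a homomorphism $F^\varphi\to F$ over $\fS$. Since $\ell(v(X^p))=p\ell(X)-pX$, part (3) gives
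\begin{equation}\label{eq:Ver}
v(X^p)\equiv[p](X)\bmod p.
\end{equation}

\begin{proposition}\label{prop:s}
There is a unique $s\in\fm$ with $\ell(s)=p\lambda$ in $K_0[[u]]$. It satisfies $s\in E\fS^\times$ and $v(\varphi(s))=[p](s)$.
\end{proposition}
\begin{proof}
Since $\varphi^i(E/p)\equiv1\bmod u^{p^i}$, the series $\ell$ has bounded denominators modulo each power of $u$. Thus it defines a homomorphism $(\fm,+_F)\to K_0[[u]]$. This is injective. Indeed, if $\ell(x)=0$, then $\sum x(0)^{p^n}=0$, so $x(0)=0$, and then $x$ and $\ell(x)$ have the same lowest term. Consider the homomorphism
\[
\Psi(x):=\ell(x)-\frac Ep\varphi(\ell(x))=x+E\sum_{n\ge0}\varphi(p^n\lambda_n)\frac{x^{p^{n+1}}-\varphi(x)^{p^n}}{p^{n+1}}.
\]
Every summand lies in $\fS$, so $\Psi(x)\in x+E\fS$. For $x\in u^j\fS$ with $j\ge1$, we have $\Psi(x)\equiv x\bmod u^{j+1}$. Hence $\Psi$ maps $u\fS$ onto $u\fS$.

Let $s_0\in p\Zp^\times$ be the solution of $\sum s_0^{p^n}=p$. Then $\Psi(s_0)\in u\fS$, so there is $s\in s_0+_Fu\fS$ with $\Psi(s)=0$. This gives $\ell(s)=\lambda_n\varphi^n(\ell(s))$ for all $n$, and so $\ell(s)=p\lambda$. It also gives $s\in E\fS$, and $s/E$ is a unit because $s(0)=s_0$. Finally, $\ell(v(\varphi(s)))=E\varphi(p\lambda)=p^2\lambda=\ell([p](s))$.
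\end{proof}

\begin{proposition}\label{prop:q}
The series $q(X):=\exp(\ft\ell(X))$ has the form $1+\ft\eta(X)$ with $\eta\in X+X^2\Ainf[[X]]$. We have $q(s)=[\epsilon]$ for a compatible system $\epsilon=(1,\zeta_p,\dots)$ of primitive $p$-power roots of unity, and $\mu:=[\epsilon]-1$ lies in $\varphi(\ft)\Ainf^\times$.
\end{proposition}
\begin{proof}
Put $f:=\ft^{-1}\log(1+\ft X)$. Then
\[
f(X)-\frac Epf^\varphi(X^p)=\frac1{p\ft}\log\frac{(1+\ft X)^p}{1+E\ft X^p}.
\]
The fraction lies in $1+p\ft X\Ainf[[X]]$ because $\ft^{p-1}\equiv E\bmod p$. Hence $f$ is of type $E$ over $\Ainf$, and $\eta=f^{-1}(\ell(X))$ is integral.

Since $q^\varphi=q\circ v$, Proposition \ref{prop:s} gives $\varphi(q(s))=q([p](s))=q(s)^p$. So $q(s)$ is a Teichm\"uller lift $[\epsilon]$. Moreover, $[\epsilon]-1=\ft\eta(s)\in\ft E\Ainf^\times$. Therefore $\theta([\epsilon])=1$ and $\epsilon-1$ has valuation $p/(p-1)$, which proves the claim.
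\end{proof}

From now on we use this $\epsilon$, and we put $t:=\log[\epsilon]$. We define $c\colon G_K\to\Zp$ by $g(\pi^\flat)=\epsilon^{c(g)}\pi^\flat$. Since the polynomials $X^{p^n}-\pi$ are irreducible, $c$ induces a homeomorphism $G_K/G_\pi\cong\Zp$.

\subsection{The ring $H$}
Let $b$ be a variable, and define $b_n\in\fS[1/p][b]$ by
\[
\beta(X)=\sum_{n\ge0}b_nX^n:=\exp(b\,\ell(X)).
\]
Then $b_n$ has degree $n$. The identity $\beta(X)\beta(Y)=\beta(F(X,Y))$ shows that $\bigoplus_n\fS b_n$ is a ring. Let $H$ be its $\fm$-adic completion. It consists of the sums $\sum h_nb_n$, where $(h_n)$ is a null sequence in $\fS$. In particular, $u$ and $E$ are non-zero divisors in $H$, and the rings $H$, $H/u^j$ and $H/E$ are $p$-torsion free.

Put $\varphi(b):=Eb$. Then $\beta^\varphi=\beta\circ v$, so $\varphi$ defines an endomorphism of $H$. By \eqref{eq:Ver}, we have $\beta^\varphi(X^p)\equiv\beta([p](X))=\beta(X)^p\bmod p$. Hence $\varphi(b_n)\equiv b_n^p\bmod p$, and $\varphi$ is a Frobenius lift.

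The element $z:=\beta(s)\in1+EH$ satisfies $\varphi(z)=\beta([p](s))=z^p$. So the continuous $W$-algebra homomorphism
\[
\rho\colon\fS\to H,\qquad u\mapsto uz
\]
commutes with $\varphi$. We have $\rho(x)-x\in uEH$ for all $x\in\fS$. In particular, $\rho(E)=Ew$ with $w\in1+uH$.

For $a\in\Zp$, the substitution $b\mapsto a\ft$ sends $\beta$ to $q^a=\sum_n\binom an\ft^n\eta^n\in\Ainf[[X]]$. It thus defines an $\fS$-algebra homomorphism $\ev_a\colon H\to\Ainf$, which commutes with $\varphi$ and sends $z$ to $[\epsilon^a]$. Therefore
\begin{equation}\label{eq:ev}
\ev_{c(g)}(\rho(x))=g(x)\qquad(g\in G_K,\ x\in\fS).
\end{equation}

\begin{lemma}\label{lem:sigma}
There is $\sigma\in X+uXH[[X]]$ such that $\rho([m](s))=\sigma([m](s))$ for all $m\ge0$.
\end{lemma}
\begin{proof}
The product $\kappa:=\prod_{n\ge0}\varphi^n(w)\in1+uH$ converges $u$-adically, and $\kappa=w\varphi(\kappa)$. It follows that both $\ell^\rho$ and $\kappa\ell$ are of type $Ew$ over $H$. By Lemma \ref{lem:Haz}, $\sigma:=(\ell^\rho)^{-1}(\kappa\ell(X))$ has coefficients in $H$. It is a homomorphism $F\to F^\rho$, and it is congruent to $X$ modulo $u$. So it suffices to show $\sigma(s)=\rho(s)$.

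In every ring $(H/u^j)[1/p]$, we have $\ell^\rho(\sigma(s))=p\kappa\lambda=\rho(p\lambda)=\ell^\rho(\rho(s))$. Thus $\ell^\rho$ kills the difference $y\in uH$ of $\sigma(s)$ and $\rho(s)$ for the law $F^\rho$. If $y\in u^jH$ with $j\ge1$, then $\ell^\rho(y)\equiv y\bmod u^{j+1}$, so $y\in u^{j+1}H$. Hence $y=0$.
\end{proof}

\subsection{The ring $\cD$}
For $f=\sum f_nX^n\in\Ainf[[X]]$, let $\partial_f\colon\fS\to\Ainf$ be the continuous $W$-linear map $u^m\mapsto f([m](s))u^m$. Thus $\partial_f=\sum f_n\Theta^{[n]}$. We call $f$ the \emph{symbol} of $\partial_f$.

\begin{lemma}\label{lem:symbol}
If $\partial_f=0$, then $f=0$.
\end{lemma}
\begin{proof}
The elements $[p^j](s)$ are non-zero and tend to $0$, and $\Ainf$ is a domain. If $f=X^rf_1$ vanishes at all of them, then so does $f_1$, and hence $f_1(0)=0$.
\end{proof}

We put $\cD:=\{\partial_f\mid f\in\fS[[X]]\}$. We give it the $\fn$-adic topology on symbols, where $\fn:=(p,u,X)\fS[[X]]$. The pairing $\langle\sum f_nX^n,\sum h_nb_n\rangle:=\sum f_nh_n$ identifies $\fS[[X]]$ with $\Hom_\fS(H,\fS)$. We extend it coefficientwise to second arguments in $H[[X]]$, so that $\langle f,\beta\rangle=f$. Since $\rho(u^m)=u^m\beta([m](s))$, we have
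\begin{equation}\label{eq:pair}
\partial_f(x)=\langle f,\rho(x)\rangle,\qquad\text{that is,}\qquad\rho(x)=\sum_nb_n\Theta^{[n]}(x).
\end{equation}

\begin{proposition}\label{prop:D}
The following hold.
\begin{enumerate}
\item $\cD$ is a topological ring under composition. The operators with symbol in $\fn^r$ form a left ideal. So does the set $J_n$ of operators with symbol in $X^n\fS[[X]]$.
\item For $x\in\{u,E\}$, we have $\cD x=x\cD$, and conjugation by $x$ is a topological automorphism of $\cD$. The symbol induces a ring isomorphism $\cD/u\cD\cong W[[X]]$.
\item The map $\fS^{\mathbb N}\to\cD$, $(a_n)\mapsto\sum a_n\Theta^n$ is a homeomorphism. In particular, $\cD=\fS\oplus\cD\Theta$, and $\cD\Theta=\{\partial\mid\partial(1)=0\}$ is free with basis $\Theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) For $f,g\in\fS[[X]]$, put $f\star g:=\langle f,g^\rho(\sigma(X))\beta(X)\rangle\in\fS[[X]]$. By \eqref{eq:pair} and Lemma \ref{lem:sigma},
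\[
\partial_f(\partial_g(u^m))=\bigl\langle f,\,g^\rho(\sigma([m](s)))\,\beta([m](s))\bigr\rangle u^m=(f\star g)([m](s))\,u^m.
\]
Hence $\partial_f\circ\partial_g=\partial_{f\star g}$. Both $\rho(u)-u$ and $\sigma-X$ lie in $u\fn H[[X]]$. Therefore, for $g\in\fn^r$,
\begin{equation}\label{eq:cong}
f\star g-fg\in\fn^{r+1}\cap u\fS[[X]].
\end{equation}
So $\fn^r$ is a left ideal. For fixed $g$, each coefficient of $f\star g$ is the pairing of $f$ with a fixed element of $H$, so $f\star g$ is continuous in $f$. These two facts give joint continuity. The set $J_n$ is a left ideal because $X$ divides $\sigma$.

(2) We have $\rho(x)=xh$ with $h\in H^\times$, so $f\star x=x\langle f,h\beta\rangle$. The map $f\mapsto\langle f,h\beta\rangle$ is the transpose of multiplication by $h$, hence a homeomorphism. The last claim follows from \eqref{eq:cong}.

(3) By \eqref{eq:cong}, the symbol $\xi_n$ of $\Theta^n$ lies in $\fn^n$ and is congruent to $X^n$ modulo $u$. So $h\mapsto\sum_n\langle\xi_n,h\rangle b_n$ is an $\fS$-linear endomorphism of $H$ which is the identity modulo $u$. It is thus an automorphism, and its transpose is the map in question.
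\end{proof}

Checking on the monomials $x=u^m$, we obtain the Leibniz rule in $\cD$:
\begin{equation}\label{eq:Leib}
\Theta\circ x=\sum_{i,j}F_{ij}\,\Theta^{[i]}(x)\,\Theta^{[j]}\qquad(x\in\fS).
\end{equation}
By Proposition \ref{prop:s}, we have $v(\varphi([m](s)))=[pm](s)$. Hence
\begin{equation}\label{eq:Frob}
\partial_f\circ\varphi=\sum_na_n\,\varphi\circ\Theta^{[n]},\qquad\text{where }f(v(X))=\sum_na_nX^n.
\end{equation}
As $\fS=\bigoplus_{i<p}u^i\varphi(\fS)$, the operators $\sum a_n\varphi\circ\Theta^{[n]}$ with $a_n\in\fS$ form the free right $\cD$-module $\cD_\varphi:=\bigoplus_{i<p}u^i\varphi\circ\cD$. By \eqref{eq:Frob}, it is also a topological left $\cD$-module. Since $\Theta\circ\varphi$ kills $1$, Proposition \ref{prop:D} (3) gives a unique element
\[
\varphi'=\sum_{i<p}u^i\varphi\circ\partial_i\in\cD_\varphi\qquad\text{such that}\qquad\Theta\circ\varphi=\varphi'\circ\Theta.
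\]

\subsection{$(\varphi,\Theta)$-modules}
\begin{definition}
Let $R$ be $\fS$ or $\cOE$. A \emph{$\Theta$-module over $R$} is a finitely generated $R$-module $M$ with a continuous $W$-linear operator $\Theta$ satisfying the following conditions.
\begin{enumerate}
\item $\Theta^n\to0$ uniformly on every finitely generated $\fS$-submodule. Hence every $\partial=\sum a_n\Theta^n\in\cD$ defines an operator $\partial_M$ on $M$.
\item $\Theta(xm)=\sum F_{ij}\Theta^{[i]}(x)\Theta^{[j]}(m)$ for all $x\in\fS$ and $m\in M$.
\end{enumerate}
A morphism is an $R$-linear map commuting with $\Theta$.
\end{definition}

\begin{lemma}\label{lem:module}
Giving $M$ the structure of a $\Theta$-module is equivalent to extending its $\fS$-module structure to a $\cD$-module structure such that $\cD\times M\to M$ is continuous. The operators in $\cD$ are then equicontinuous on $M$.
\end{lemma}
\begin{proof}
Let $M$ be a $\Theta$-module. By (1) and the continuity of $\Theta$, the powers of $\Theta$ are equicontinuous, and hence so are all $\partial_M$. As $\partial\mapsto\partial_M(m)$ is continuous, we get joint continuity. We have $(\partial\Theta)_M=\partial_M\Theta_M$ by definition, and $(\Theta x)_M=\Theta_Mx$ by (2) and \eqref{eq:Leib}. For $\partial=\sum a_n\Theta^n$, it follows that
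\[
\Theta_M\partial_M=\sum(\Theta a_n)_M\Theta_M^n=\sum(\Theta a_n\Theta^n)_M=(\Theta\partial)_M.
\]
Iterating and summing, we get $\partial'_M\partial_M=(\partial'\partial)_M$.

Conversely, for a continuous action, (2) follows from \eqref{eq:Leib}. Let $L$ be a finitely generated $\fS$-submodule and let $U$ be an open $\fS$-submodule. By continuity, $\Theta^n(u^jL)\subseteq U$ for some $j$ and all large $n$. Since $L/u^jL$ is finitely generated over $W$, (1) follows.
\end{proof}

We will use the following three constructions.

\emph{Localization.} Let $N$ be a $\Theta$-module over $\fS$ and let $x\in\{u,E\}$. The action of $\cD$ extends uniquely to $N[1/x]$, by $\partial(x^{-j}m):=x^{-j}(x^j\partial x^{-j})(m)$. Each $x^jN$, for $j\in\mathbb Z$, is stable. Completing $N[1/u]$, we obtain a $\Theta$-module $\cOE\otimes_\fS N$ over $\cOE$.

\emph{Stable lattices.} Let $M$ be a $\Theta$-module over $\cOE$ killed by a power of $p$. Every lattice $L$ is contained in a $\cD$-stable one. Indeed, equicontinuity gives $u^j\cD L=\cD u^jL\subseteq L$ for some $j$, so $\cD L$ is a lattice.

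\emph{Frobenius pullback.} If $M$ is a $\Theta$-module, so is $\varphi^*M=\bigoplus_{i<p}u^i\otimes M=\cD_\varphi\otimes_\cD M$. We have $\Theta(1\otimes m)=\sum v_n\otimes\Theta^{[n]}(m)$.

\begin{proposition}\label{prop:matrix}
Let $N$ be a free $\fS$-module with basis $e=(e_1,\dots,e_d)$.
\begin{enumerate}
\item The formula $\Theta(e)=eC$ defines a bijection between $\Theta$-module structures on $N$ and matrices $C\in M_d(\fS)$ which are nilpotent modulo $\fm$.
\item Fix such a matrix $C$. If $e'=(e_1',\dots,e_d')$ are elements of any $\cD$-module with $\Theta(e')=e'C$, then the $\fS$-linear map $e_j\mapsto e_j'$ is $\cD$-linear.
\end{enumerate}
\end{proposition}
\begin{proof}
For a $\Theta$-module, $C\bmod\fm$ is the matrix of the nilpotent $k$-linear operator $\Theta$ on $N/\fm N$. Conversely, let $C$ be nilpotent modulo $\fm$. Put $r_j:=\Theta e_j-\sum_iC_{ij}e_i$ in the free module $\bigoplus\cD e_i$. We claim that
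\[
\bigoplus\cD e_i=\bigoplus\fS e_i\oplus\bigoplus\cD r_j.
\]
This asserts that an $\fS$-linear map between products of copies of $\fS$ is bijective, so it can be checked modulo $\fm$. There it says that $k[[X]]^d=k^d\oplus(X-C)k[[X]]^d$ and that $X-C$ is injective. Both hold because $C$ is nilpotent.

Thus $N$ is identified with the $\cD$-module with generators $e_i$ and relations $r_j$. This proves (2) and the uniqueness in (1). The submodules $\fm^rN$ are stable under $\cD$. The symbol of $\Theta\circ u^j$ is $u^jF(X,[j](s))$, which is congruent to $u^jX$ modulo $u^j\fm$. So $\Theta$ acts on $\fm^rN/\fm^{r+1}N$ through $C\bmod\fm$. Hence $\Theta^n\to0$ uniformly, and $N$ is a $\Theta$-module.
\end{proof}

\begin{definition}\label{def:phiTheta}
A \emph{Breuil--Kisin module} is a finite free $\fS$-module $N$ with an $\fS[1/E]$-linear isomorphism $\Phi\colon(\varphi^*N)[1/E]\to N[1/E]$. An \emph{\'etale $\varphi$-module} is a finitely generated $\cOE$-module $M$ with a linear isomorphism $\Phi\colon\varphi^*M\to M$. We write $\varphi(m):=\Phi(1\otimes m)$.

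A \emph{$(\varphi,\Theta)$-module over $\fS$} (resp. \emph{over $\cOE$}) is a Breuil--Kisin module (resp. an \'etale $\varphi$-module) with a $\Theta$-module structure such that $\Phi$ commutes with $\Theta$. The categories are denoted by $\Mod_{\varphi,\Theta}(\fS)$ and $\Mod_{\varphi,\Theta}(\cOE)$. An object $N$ of the first is \emph{crystalline} if $\Theta(N)\subseteq uN$.
\end{definition}

\begin{remark}\label{rem:matrices}
The identities \eqref{eq:Frob} and $\Theta\circ\varphi=\varphi'\circ\Theta$ hold on every $(\varphi,\Theta)$-module. Conversely, over $\fS$, Proposition \ref{prop:matrix} (2) applied to $\varphi^*N$ shows that $\Phi$ commutes with $\Theta$ as soon as $\Theta(\varphi(e))=\varphi'(\Theta(e))$ for one basis $e$.
\end{remark}

\section{$(\varphi,\Theta)$-modules and Galois representations}
\subsection{Construction of the functor}
By \cite[Proposition A.1.2.6]{Fon90} and the theory of the field of norms, $M\mapsto T(M):=\tM^{\varphi=1}$ is an exact tensor equivalence from \'etale $\varphi$-modules to finitely generated $\Zp$-representations of $G_\pi$, and $\tM=\tA\otimes_{\Zp}T(M)$. We use $\Theta$ to extend the action to $G_K$.

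For $g\in G_K$, put $b_n(g):=\ev_{c(g)}(b_n)\in\Ainf$, so that $q^{c(g)}=\sum b_n(g)X^n$. By \eqref{eq:ev} and \eqref{eq:pair}, we have $g(x)=\sum b_n(g)\Theta^{[n]}(x)$ for $x\in\fS$. Consequently, for $g,h\in G_K$ and $x\in\fS$, the following equalities of maps $\fS\to\Ainf$ hold:
\begin{align}
\sum_nb_n(g)\,\Theta^{[n]}\circ x&=g(x)\sum_nb_n(g)\,\Theta^{[n]},\label{eq:semi}\\
\sum_{j,n}g(b_n(h))\,b_j(g)\,\Theta^{[j]}\circ\Theta^{[n]}&=\sum_nb_n(gh)\,\Theta^{[n]}.\label{eq:group}
\end{align}
The double family $\Theta^{[j]}\circ\Theta^{[n]}$ tends to $0$ in $\cD$ by Proposition \ref{prop:D} (1).

\begin{lemma}\label{lem:unique}
Let $M$ be a finitely generated $\cOE$-module.
\begin{enumerate}
\item Let $\tau\colon\cD\to M$ be continuous and $\fS$-linear. If each operator in $\cD$ appearing in \eqref{eq:semi} or \eqref{eq:group} is replaced by its image under $\tau$, the resulting equality holds in $\tM$.
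\item Let $(m_n)$ be a null sequence in $\tM$. If $\sum b_n(g)m_n=0$ for all $g\in G_K$, then $m_n=0$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
A null sequence $(m_n)$ defines a continuous $\Ainf$-linear map $\Ainf[[X]]\to\tM$, $X^n\mapsto m_n$. For (1), the two equalities hold between symbols by Lemma \ref{lem:symbol}, and we apply this map with $m_n=\tau(\Theta^{[n]})$. In (2), the map kills $q^a$ for all $a$, hence $(q-1)^n=\ft^n\eta^n$, hence $\eta^n$. The polynomials in $\eta$ are dense in $\Ainf[[X]]$, so the map is zero.
\end{proof}

\begin{proposition}\label{prop:functor}
Let $M\in\Mod_{\varphi,\Theta}(\cOE)$. The formula
\begin{equation}\label{eq:Taylor}
g(m):=\sum_{n\ge0}b_n(g)\otimes\Theta^{[n]}(m)\qquad(m\in M)
\end{equation}
defines a continuous semi-linear action of $G_K$ on $\tM$, which commutes with $\varphi$ and extends the action of $G_\pi$. The resulting functor $T\colon\Mod_{\varphi,\Theta}(\cOE)\to\Rep_{\Zp}(G_K)$ to finitely generated $\Zp$-representations is fully faithful.
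\end{proposition}
\begin{proof}
We apply Lemma \ref{lem:unique} (1) to $\tau(\partial)=\partial(m)$. By \eqref{eq:semi}, $g(xm)=g(x)g(m)$ for $x\in\fS$, and therefore for $x\in\cOE$. So $g$ extends semi-linearly to $\tM$. By \eqref{eq:group}, this is a group action. It is continuous because the series converges uniformly in $g$. The group $G_\pi$ fixes $M$ because $c$ vanishes on it. The action commutes with $\varphi$ by \eqref{eq:Frob} and the identity $q^{a}\circ v=(q^a)^\varphi$.

A $G_K$-equivariant map $T(M)\to T(M')$ comes from a unique morphism of \'etale $\varphi$-modules $M\to M'$. Its extension to $\tM$ is $G_K$-equivariant, so it commutes with $\Theta$ by Lemma \ref{lem:unique} (2).
\end{proof}

\subsection{The equivalence over $\cOE$}
We need one result on prisms. Recall that a \emph{Laurent $F$-crystal} $\mathcal M$ on $\cO_K$ assigns to every bounded prism $(A,I)$ with a map $\cO_K\to A/I$ a finite projective $A[1/I]^\wedge_p$-module $\mathcal M(A)$ and an isomorphism $\varphi^*\mathcal M(A)\cong\mathcal M(A)$, compatibly with base change.

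\begin{theorem}[{\cite{Wu21}, \cite[Corollary 3.8]{BS23}}]\label{thm:Laurent}
The functor $\mathcal M\mapsto\mathcal M(\Ainf)^{\varphi=1}$ is an equivalence from Laurent $F$-crystals on $\cO_K$ to free $\Zp$-representations of $G_K$. Here $G_K$ acts by functoriality.
\end{theorem}

\begin{theorem}\label{thm:etale}
The functor $T\colon\Mod_{\varphi,\Theta}(\cOE)\to\Rep_{\Zp}(G_K)$ is an equivalence.
\end{theorem}
\begin{proof}
The functor is exact and fully faithful, so its essential image is closed under kernels and cokernels. A finite representation is the cokernel of a map of free ones. A general $T$ is the kernel of $T/p^r\oplus T/T_{\mathrm{tor}}\to T/(p^rT+T_{\mathrm{tor}})$ for large $r$. So it suffices to treat a free representation $T$.

Let $\mathcal M$ be its Laurent $F$-crystal, and put $M:=\mathcal M(\fS)$. Then $\tM=\mathcal M(\Ainf)=\tA\otimes T$. The pair $(H,EH)$ is a bounded prism over $\cO_K$. The inclusion $\fS\to H$, the map $\rho$ and the maps $\ev_a$ are morphisms of prisms over $\cO_K$. The inclusion identifies $\mathcal M(H)$ with $H[1/E]^\wedge_p\otimes_{\cOE}M$, which consists of the sums $\sum b_n\otimes m_n$ with $(m_n)$ a null sequence in $M$. So $\rho$ induces a $\rho$-semi-linear map
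\[
M\to\mathcal M(H),\qquad m\mapsto\sum b_n\otimes m_n.
\]
Applying $\ev_{c(g)}$ and using \eqref{eq:ev}, we obtain $g(m)=\sum b_n(g)m_n$. In particular, $m_0=m$.

Define $\partial_f\cdot m:=\sum f_nm_n$. This is continuous and $\fS$-linear in $f$. By semi-linearity, it is equicontinuous in $m$. It remains to prove associativity. Comparing $g(xm)=g(x)g(m)$ with \eqref{eq:semi} and using Lemma \ref{lem:unique}, we get $\Theta^{[j]}\cdot(xm)=(\Theta^{[j]}x)\cdot m$ for $x\in\fS$. Next, put
\[
y_{j,n}:=\Theta^{[j]}\cdot(\Theta^{[n]}\cdot m)-(\Theta^{[j]}\Theta^{[n]})\cdot m,
\]
which tends to $0$. By \eqref{eq:group} and Lemma \ref{lem:unique} (1),
\[
0=g(h(m))-(gh)(m)=\sum_ng(b_n(h))\sum_jb_j(g)\,y_{j,n}.
\]
We apply $g^{-1}$ and let $h$ vary. Lemma \ref{lem:unique} (2) gives $\sum_jb_j(g)y_{j,n}=0$. Letting $g$ vary, we get $y_{j,n}=0$.

By linearity and continuity in $\partial$, the equality $\partial\cdot(\partial'\cdot m)=(\partial\partial')\cdot m$ now holds for all $\partial$ and $m$ when $\partial'=x$ or $\partial'=\Theta^{[n]}$. It then holds for $\partial'=x\Theta^{[n]}$, and so for all $\partial'$. Thus $M$ is a $\Theta$-module satisfying \eqref{eq:Taylor}.

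Finally, the natural action of $G_K$ on $\tA\otimes\varphi^*M=\varphi^*\tM$ is also given by \eqref{eq:Taylor}. This follows from \eqref{eq:Frob} and $q^a\circ v=(q^a)^\varphi$ for the elements $1\otimes m$, and from \eqref{eq:semi} in general. As $\Phi$ is $G_K$-equivariant, it commutes with $\Theta$ by Lemma \ref{lem:unique} (2).
\end{proof}

\begin{corollary}\label{cor:tensor}
The $(\varphi,\Theta)$-module of $T(M)\otimes T(M')$ is $M\otimes M'$, with
\[
\Theta(m\otimes m')=\sum_{i,j}F_{ij}\,\Theta^{[i]}(m)\otimes\Theta^{[j]}(m').
\]
\end{corollary}
\begin{proof}
Expand $g(m)\otimes g(m')$ by means of $\beta(X)\beta(Y)=\beta(F(X,Y))$, and apply Lemma \ref{lem:unique} (2).
\end{proof}

\subsection{Summary of Breuil--Kisin modules}
Let $\cO\subseteq K_0[[u]]$ be the ring of functions on the open unit disc, and put $\cO':=\cO[1/\varphi(\lambda)]$. We have the usual embeddings $\cO'\subseteq B^+_\crys$ and $\cO[1/\lambda]\subseteq B_\crys$. Since $t/\mu$ is a unit of $A_\crys$ (\cite[Lemma 12.2]{BMS}), so is $t/\varphi(\ft)$. In particular, $\ft$ is invertible in $B_\crys$.

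The results of \cite{Kis06} are stated contravariantly and for effective modules. We obtain the following form by dualizing and twisting.

\begin{theorem}\label{thm:Kisin}
For a Breuil--Kisin module $N$, put $T(N):=T(\cOE\otimes N)$ and $V:=T(N)[1/p]$.
\begin{enumerate}
\item \textup{(\cite[Proposition 2.1.12]{Kis06})} The functor $N\mapsto\cOE\otimes N$ is fully faithful.
\item \textup{(\cite[Lemma 4.26]{BMS}, twisted by $\varphi^{-1}$)} We have $\Ainf[1/\ft]\otimes N=\Ainf[1/\ft]\otimes T(N)$. In particular, $B_\crys\otimes N=B_\crys\otimes V$.
\item \textup{(\cite[Lemma 1.2.6]{Kis06})} There is a $K_0$-subspace $D\subseteq\cO[1/\lambda]\otimes N$ with $\varphi(D)=D$ and $\cO[1/\lambda]\otimes_{K_0}D=\cO[1/\lambda]\otimes_\fS N$.
\item \textup{(\cite[Proposition 2.1.5 and its proof, Lemma 2.1.15]{Kis06})} If $T$ is a lattice in a semi-stable representation, then $T|_{G_\pi}=T(N)$ for some $N$. In (3) one can then take for $D$ the image of $D_\st(V)$ under the map $B_\st\otimes V\to B_\crys\otimes V$ given by $\log[\pi^\flat]\mapsto0$.
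\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Proposition 5.1.3, Th\'eor\`eme 5.3.7]{Fon94}}]\label{thm:Fontaine}
The following hold.
\begin{enumerate}
\item If $x\in\Ainf$ and $\varphi^j(x)\in t^nB^+_\dR$ for all $j\ge0$, then $x\in\mu^n\Ainf$.
\item If $x\in B_\crys$ and $\varphi^j(x)\in B^+_\dR$ for all $j\ge0$, then $\varphi^2(x)\in B^+_\crys$.
\end{enumerate}
\end{theorem}

\subsection{Proof of the main theorem}
Let $N$ be a Breuil--Kisin module, and suppose that we are given an extension to $G_K$ of the action of $G_\pi$ on $T(N)$. By Theorem \ref{thm:etale}, $\Theta$ acts on $M:=\cOE\otimes N$. We determine when it preserves $N$.

Let $x$ be an element of $\tM$ or of $B_\dR\otimes V$ which is fixed by $G_\pi$. For $a\in\Zp$, we write $x(a):=g(x)$, where $g$ is any element with $c(g)=a$. We put
\[
\Delta^nx:=\sum_{a=0}^n(-1)^{n-a}\binom nax(a).
\]
For $f=\sum f_nX^n\in\Ainf[[X]]$ and $m\in M$, we put $f\cdot m:=\sum f_n\otimes\Theta^{[n]}(m)$. Then \eqref{eq:Taylor} reads $m(a)=q^a\cdot m$, and so
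\begin{equation}\label{eq:Mahler}
\Delta^nm=\ft^n\,(\eta^n\cdot m).
\end{equation}

\begin{proposition}\label{prop:stable}
Let $D$ be as in Theorem \ref{thm:Kisin} (3), and put $\Lambda:=B^+_\dR\otimes_{K_0}D$. The following are equivalent.
\begin{enumerate}
\item $\Theta(N)\subseteq N$.
\item $\Delta^n(N)\subseteq\ft^n\Ainf\otimes N$ for all $n$.
\item $\Delta^n(D)\subseteq t^n\Lambda$ for all $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
If (1) holds, then $N$ is stable under $\cD$, and (2) follows from \eqref{eq:Mahler}. If (2) holds, then $\eta^n\cdot N\subseteq\Ainf\otimes N$ for all $n$. Since $X$ is a power series in $\eta$ over $\Ainf$, we get $\Theta(N)\subseteq(\Ainf\otimes N)\cap M$. This intersection is $N$, because $\Ainf\cap\cOE=\fS$.

Let $\mathcal A$ be the set of $G_\pi$-fixed $x\in\Lambda$ with $\Delta^nx\in t^n\Lambda$ for all $n$. We claim that it is an $\cO'$-module. An element $y\in\cO'$ has no pole at $u=\pi$. By Taylor's formula, its conjugate under an element $g$ with $c(g)=a$ is a power series in $at$ whose coefficients in $B^+_\dR$ are independent of $a$. So the $j$-th difference of this function of $a$ has values in $t^jB^+_\dR$. The claim now follows from the Leibniz rule for differences.

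For every $j\ge1$, the image under $\varphi^j$ of a basis $e_1,\dots,e_d$ of $N$ is a basis of $\cO'\otimes D$, and hence of $\Lambda$. Assume (2). As $\varphi(\ft)\in tB^+_\dR$, we get $\varphi(N)\subseteq\mathcal A$. Hence $D\subseteq\mathcal A$, which is (3).

Assume (3). Then $\varphi^j(N)\subseteq\mathcal A$ for all $j\ge1$. Let $m\in N$. By Theorem \ref{thm:Kisin} (2), we can write $\Delta^nm=\ft^{-h}\sum\alpha_ie_i$ with $h\ge0$ and $\alpha_i\in\Ainf$. For $j\ge1$, we have $\varphi^j(\Delta^nm)\in t^n\Lambda$ and $\varphi^j(\ft)\in tB^+_\dR$, so $\varphi^j(\alpha_i)\in t^{n+h}B^+_\dR$. Theorem \ref{thm:Fontaine} (1) gives $\varphi(\alpha_i)\in\mu^{n+h}\Ainf=\varphi(\ft^{n+h}\Ainf)$. This proves (2).
\end{proof}

\begin{proposition}\label{prop:semistable}
If $\Theta(N)\subseteq N$, then $V$ is semi-stable.
\end{proposition}
\begin{proof}
We first show that $\Delta^n(D)=0$ for large $n$. The matrix coefficients of $\Delta^n\colon D\to B_\crys\otimes D$ define a $\varphi$-equivariant map
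\[
W(\overline k)\otimes_W(D\otimes_{K_0}D^\vee)\to B_\crys.
\]
Its image lies in $t^nB^+_\dR$ by Proposition \ref{prop:stable}. By the Dieudonn\'e--Manin theorem, the source is spanned by finitely many vectors, each satisfying an equation $\varphi^h=p^r$ with $h\ge1$. Let $t^ny$ be the image of such a vector. Then $\varphi^j(y)\in B^+_\dR$ for all $j$, and $y=p^{nh-r}\varphi^h(y)$. By Theorem \ref{thm:Fontaine} (2), $y\in B^+_\crys$. Since $A_\crys$ is stable under $\varphi$ and $p$-adically separated, $y=0$ as soon as $nh>r$.

It follows that, for $x\in D$, the function $a\mapsto x(a)$ agrees on $\mathbb Z_{\ge0}$ with a polynomial $P_x$ whose coefficients lie in $B_\crys\otimes V$. By continuity, it agrees with $P_x$ on $\Zp$. Let $\chi$ be the cyclotomic character. The relation $c(gh)=c(g)+\chi(g)c(h)$ gives the identity of polynomials
\[
P_x^g(a)=P_x(c(g)+\chi(g)a).
\]
The element $a_0:=-\log[\pi^\flat]/t\in B_\st$ satisfies $c(g)+\chi(g)g(a_0)=a_0$. Hence $P_x(a_0)$ is fixed by $G_K$. The $K_0$-linear map $D\to D_\st(V)$, $x\mapsto P_x(a_0)$ is injective, because setting $\log[\pi^\flat]=0$ recovers $x$. As $\dim_{K_0}D=\dim V$, the representation is semi-stable.
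\end{proof}

Suppose now that $V$ is semi-stable, and take $D$ as in Theorem \ref{thm:Kisin} (4). Since $g(\log[\pi^\flat])=\log[\pi^\flat]+c(g)t$, we have
\begin{equation}\label{eq:nu}
x(a)=\exp(at\nu)\,x\qquad(x\in D).
\end{equation}
Here $\nu$ is the nilpotent endomorphism of $D\cong D_\st(V)$ given, up to sign, by the monodromy operator. So $V$ is crystalline if and only if $\nu=0$.

\begin{proposition}\label{prop:converse}
If $V$ is semi-stable, then $\Theta(N)\subseteq N$. Moreover, $V$ is crystalline if and only if $\Theta(N)\subseteq uN$.
\end{proposition}
\begin{proof}
By \eqref{eq:nu}, condition (3) of Proposition \ref{prop:stable} holds. This proves the first claim.

Let $I$ be the kernel of the natural map $B^+_\crys\to W(\overline k)[1/p]$; it contains $u$ and $t$. Fix $g$ with $c(g)=1$. For $y=\sum y_ju^j\in\cO$, we have
\[
g(y)-y=u\mu\sum_{j\ge1}y_ju^{j-1}\bigl(1+[\epsilon]+\dots+[\epsilon]^{j-1}\bigr)\in tI.
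\]
The same conclusion then holds for $y\in\cO'$. Let $m\in N$. Since $\varphi(m)\in\cO'\otimes D$, the formulas \eqref{eq:Mahler} and \eqref{eq:nu} give
\[
\varphi(\ft)\,\varphi(\eta\cdot m)=(g-1)\varphi(m)\equiv t\,(1\otimes\nu)(\varphi(m))\mod tI\otimes D.
\]
Now $\varphi(\ft)/t$ is a unit of $B^+_\crys$, and $\varphi$ sends a basis of $N$ to a basis of $B^+_\crys\otimes D$. Hence $\nu=0$ if and only if $\eta\cdot m$ has image $0$ in $W(\overline k)\otimes_WN/uN$ for all $m\in N$.

By Proposition \ref{prop:D} (2), $\Theta^{[n]}$ acts on $N/uN$ as $\Theta^n$. So this image is $\overline\eta(\Theta)(m)$, where $\overline\eta\in X\cdot W(\overline k)[[X]]^\times$ is the reduction of $\eta$. It vanishes for all $m$ if and only if $\Theta=0$ on $N/uN$.
\end{proof}

\begin{theorem}\label{thm:main}
The functor $N\mapsto T(N)$, with the action \eqref{eq:Taylor}, is an equivalence
\[
\Mod_{\varphi,\Theta}(\fS)\xrightarrow{\ \sim\ }\Rep^{\st}_{\Zp}(G_K)
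\]
onto the category of $G_K$-stable lattices in semi-stable representations. The crystalline $(\varphi,\Theta)$-modules correspond to the lattices in crystalline representations.
\end{theorem}
\begin{proof}
The functor has values in $\Rep^\st_{\Zp}(G_K)$ by Proposition \ref{prop:semistable}. It is fully faithful by Proposition \ref{prop:functor} and Theorem \ref{thm:Kisin} (1). Let $T$ be a semi-stable lattice, and let $N$ be the Breuil--Kisin module of Theorem \ref{thm:Kisin} (4). By Proposition \ref{prop:converse}, it is stable under the operator $\Theta$ on $\cOE\otimes N$ given by Theorem \ref{thm:etale}. Thus $N$ is a $(\varphi,\Theta)$-module over $\fS$ with $T(N)=T$. The last claim is also contained in Proposition \ref{prop:converse}.
\end{proof}

\subsection{Crystalline Breuil--Kisin modules}
Let $N$ be a Breuil--Kisin module with basis $e$, and write $\varphi(e)=eP$ with $P\in GL_d(\fS[1/E])\subseteq GL_d(K_0[[u]])$. The map $Z\mapsto P(0)\varphi(Z)P^{-1}$ is a $u$-adic contraction of $1+uM_d(K_0[[u]])$. Let $Z$ be its fixed point. The ring $\cD$ acts on $K_0[[u]]=\varprojlim_j(\fS/u^j)[1/p]$, and we apply $\Theta$ to matrices entrywise.

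\begin{theorem}\label{thm:criterion}
The following are equivalent.
\begin{enumerate}
\item The action of $G_\pi$ on the lattice $T(N)$ extends to a crystalline action of $G_K$.
\item The matrix $C:=Z^{-1}\Theta(Z)$ has entries in $\fS$.
\end{enumerate}
In this case, the operator $\Theta$ on $N$ is given by $\Theta(e)=eC$.
\end{theorem}
\begin{proof}
Put $\widehat N:=K_0[[u]]\otimes N$, which contains $N[1/E]$. Its basis $\delta:=eZ^{-1}$ satisfies $\varphi(\delta)=\delta P(0)$.

Assume (1). By Proposition \ref{prop:converse}, $N$ is a crystalline $(\varphi,\Theta)$-module. The action of $\cD$ and the relation $\Theta\circ\varphi=\varphi'\circ\Theta$ extend to $\widehat N$ by $u$-adic continuity, and $\Theta(\widehat N)\subseteq u\widehat N$. If all $\Theta(\delta_i)$ lie in $u^j\widehat N$, then the entries of
\[
\Theta(\delta)P(0)=\Theta(\varphi(\delta))=\varphi'(\Theta(\delta))
\]
lie in $u^{pj}\widehat N$. Hence $\Theta(\delta)=0$. For $x\in\fS$, the operator $\Theta\circ x-\Theta(x)$ lies in $\cD\Theta$, so $\Theta(x\delta_i)=\Theta(x)\delta_i$. By continuity, this holds for $x\in K_0[[u]]$. Therefore $\Theta(e)=\delta\,\Theta(Z)=eC$, and $C$ is integral.

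Assume (2). Let $\cD$ act on $\widehat N$ through the coordinates in the basis $\delta$. Then $\Theta(e)=eC$, and $C\equiv0\bmod u$. By Proposition \ref{prop:matrix}, $N$ is a $\cD$-submodule of $\widehat N$ and a $\Theta$-module. Since $\varphi(\delta)=\delta P(0)$ and $P(0)$ is constant, the relation $\Theta\circ\varphi=\varphi'\circ\Theta$ holds on $\widehat N$. By Remark \ref{rem:matrices}, $N$ is a $(\varphi,\Theta)$-module. It is crystalline because $\Theta(N)\subseteq N\cap u\widehat N=uN$. Theorem \ref{thm:main} now gives (1).
\end{proof}

\begin{example}
For $d=1$ and $P=E$, we have $Z=\lambda^{-1}$. Let $\kappa\in H^\times$ be as in the proof of Lemma \ref{lem:sigma}, so that $\rho(\lambda)=\kappa\lambda$. Then $C=\lambda\Theta(\lambda^{-1})=\langle X,\kappa^{-1}\rangle\in\fS$. The corresponding lattice is $\Zp(-1)$.
\end{example}

\subsection{Galois cohomology}
For $M\in\Mod_{\varphi,\Theta}(\cOE)$, let $\cC(M)$ be the complex $M\to M\oplus M\to M$ in degrees $0,1,2$, with differentials
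\[
m\mapsto\bigl((\varphi-1)m,\ \Theta m\bigr),\qquad(x,y)\mapsto\Theta x-(\varphi'-1)y.
\]
As in \cite{Her98}, we compare it with Galois cohomology by showing that its higher cohomology is effaceable.

\begin{lemma}\label{lem:U}
There are $(\varphi,\Theta)$-modules $\fS=U_1\subseteq U_2\subseteq\cdots$ over $\fS$ with the following properties. Each $U_n$ is a direct summand of $U_{n+1}$ as an $\fS$-module, $\varphi(U_n)\subseteq U_n$, and $\Theta$ maps $U_{n+1}/\fm$ onto $U_n/\fm$.
\end{lemma}
\begin{proof}
The quotient $Q_n:=\cD/J_n$ is a $\Theta$-module, free of rank $n$ over $\fS$. The $\cD$-linear map $\cD\to\cD_\varphi$, $\partial\mapsto\partial\circ\varphi$ induces a map $Q_n\to\varphi^*Q_n$. By \eqref{eq:Frob}, this is the endomorphism $f\mapsto f\circ v$ of $\fS[X]/X^n$. It becomes invertible after inverting $E$, and its inverse makes $Q_n$ a $(\varphi,\Theta)$-module.

Let $U_n$ be the dual Breuil--Kisin module. It is stable under $\varphi$, and it is a $(\varphi,\Theta)$-module by Theorem \ref{thm:main} applied to the dual of $T(Q_n)$. The projections $Q_{n+1}\to Q_n$ give the inclusions.

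The pairing $U_n\otimes Q_n\to\fS$ commutes with $\Theta$, and $\Theta(\fS)\subseteq\fm$. By Corollary \ref{cor:tensor}, the pairing modulo $\fm$ kills the image of $F(\Theta\otimes1,1\otimes\Theta)$. Now $F(X,Y)$ is a unit multiple of $X-[-1](Y)$. Hence $\Theta$ on $U_n/\fm$ is the transpose of multiplication by $[-1](X)$ on $Q_n/\fm=k[X]/X^n$. Its image is therefore $U_{n-1}/\fm$.
\end{proof}

\begin{lemma}\label{lem:efface}
Let $M\in\Mod_{\varphi,\Theta}(\cOE)$ be killed by $p^r$, and let $i\in\{1,2\}$. Every class in $H^i(\cC(M))$ vanishes in $H^i(\cC(M'))$ for some $(\varphi,\Theta)$-module $M'\supseteq M$ killed by $p^r$.
\end{lemma}
\begin{proof}
Let $(x,y)$ be a $1$-cocycle, and let $L$ be a $\cD$-stable lattice containing $y$. We put
\[
L':=\bigl(L\oplus(\cD/p^r)e\bigr)\big/\cD(\Theta e-y).
\]
By Proposition \ref{prop:D} (3), this is a $\Theta$-module with underlying $\fS$-module $L\oplus(\fS/p^r)e$. Put $M':=L'[1/u]$ and $\varphi(e):=e+x$. The $\cD$-module $\varphi^*L'$ is obtained from $\varphi^*L$ in the same way, with generator $1\otimes e$. So $\Phi$ is $\cD$-linear provided that $\Theta(\varphi(e))=\varphi'(\Theta(e))$. This is the cocycle condition $y+\Theta x=\varphi'y$. In $\cC(M')$, the cocycle $(x,y)$ is the coboundary of $e$.

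Let $m\in M$ represent a class of degree $2$, and let $L$ be a $\cD$-stable lattice containing $m$. For large $j$, the lattice $L_0:=u^jL$ satisfies $\varphi(L_0)\subseteq uL_0$. The $\cD$-module $L/L_0$ has a finite filtration whose graded pieces are $k$ with $\Theta=0$. Put $U:=\bigcup U_n$. By Corollary \ref{cor:tensor}, the induced filtration on $U\otimes L/L_0$ is stable under $\Theta$, and its graded pieces are $U/\fm$. So $\Theta$ is surjective on $U\otimes L/L_0$ by Lemma \ref{lem:U}. Thus, for some $n$,
\[
1\otimes m\in\Theta(U_n\otimes L)+U_n\otimes L_0.
\]
The operator $\varphi'$ maps $u^a(U_n\otimes L_0)$ into $u^{a+1}(U_n\otimes L_0)$ for all $a\ge0$. Hence $\varphi'-1$ is bijective on $U_n\otimes L_0$, and $m$ is a coboundary in $M':=U_n\otimes M$.
\end{proof}

\begin{theorem}\label{thm:Herr}
For every $M\in\Mod_{\varphi,\Theta}(\cOE)$, there are natural isomorphisms
\[
H^i(\cC(M))\cong H^i_{\mathrm{cont}}(G_K,T(M))\qquad(i\ge0).
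\]
\end{theorem}
\begin{proof}
By Theorem \ref{thm:etale} and passage to filtered colimits, we regard $\cC$ as an exact functor on discrete $p$-primary torsion $G_K$-modules $T$. For finite $T=T(M)$, we have $M^{\varphi=1}=T^{G_\pi}$. By Lemma \ref{lem:unique} (2) and Proposition \ref{prop:D} (3), an element of $M$ is fixed by $G_K$ if and only if it is killed by $\Theta$. Hence $H^0(\cC(T))=T^{G_K}$. By Lemma \ref{lem:efface}, the higher cohomology of $\cC$ vanishes on injective objects. So $H^i(\cC(T))\cong H^i(G_K,T)$ for all such $T$.

Let $I^\bullet(T)$ be the standard resolution by the modules of continuous maps $G_K^{\bullet+1}\to T$. Its terms are acyclic, so the natural maps
\[
\cC(T)\longrightarrow\operatorname{Tot}\,\cC(I^\bullet(T))\longleftarrow I^\bullet(T)^{G_K}
\]
are quasi-isomorphisms. For general $M$, we apply this to $T(M)/p^r$. The three inverse systems have surjective transition maps, so we can pass to the limit over $r$.
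\end{proof}

\end{document}
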